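\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{url}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}

\newcommand{\load}{\mathrm{load}}

\begin{document}

\title{A 29-Approximation Algorithm for the Bottleneck Asymmetric Traveling Salesman Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic $29$-approximation algorithm for the {\it bottleneck asymmetric traveling salesman problem}, which asks for a Hamiltonian cycle in an asymmetric metric whose longest arc is as short as possible. An, Kleinberg, and Shmoys obtained a guarantee of $O(\log n/\log\log n)$ by a reduction to thin trees, and the recent proof of the strong thin tree conjecture turns that guarantee into an unspecified constant. Our algorithm does not use thin trees. Using depth-first search and network flows, it rounds any Held-Karp solution to a spanning circuit that visits each vertex at most $15$ times. The method also handles nonuniform bounds almost without loss: if some spanning circuit visits each vertex $v$ at most $b_v$ times, we find one with at most $(1+\epsilon)b_v+O(\log(1/\epsilon))$ visits to each $v$.
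\end{abstract}

\section{Introduction}\label{s:int}

The input to the {\it bottleneck asymmetric traveling salesman problem} is a set of $n$ vertices with a nonnegative cost $c(u,v)$ on each ordered pair. The costs obey the triangle inequality but need not be symmetric. The goal is a Hamiltonian cycle whose most expensive arc is as cheap as possible. We give a deterministic $29$-approximation algorithm for this problem. Its main ingredient is an elementary way of rounding a fractional tour to a connected integral one while keeping every vertex degree small.

The neighboring variants of the traveling salesman problem (TSP) all have algorithms with modest constant guarantees. For the min-sum symmetric problem, the ratio $3/2$ of Christofides~\cite{C76} and Serdyukov~\cite{S78} was slightly improved by Karlin, Klein, and Oveis Gharan~\cite{KKO}. For the bottleneck symmetric problem, Lau~\cite{L81} and Parker and Rardin~\cite{PR} achieve the ratio $2$. No smaller ratio is possible unless P=NP, and this lower bound carries over to our problem. For the min-sum asymmetric problem, Svensson~\cite{S15} gave a constant guarantee for node-weighted metrics, and Svensson, Tarnawski, and V\'egh~\cite{STV} gave one in general. The constant was reduced by Traub and Vygen~\cite{TV} and is now below $15$~\cite{V26}. These min-sum algorithms bound a total cost, and their guarantees allow a tour to pass through a single vertex many times.

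Repeated visits are the central issue under the bottleneck objective. Let $G$ be the digraph of arcs whose cost is at most a threshold $\tau$, and let $G^p$ contain the arc $\langle u,v\rangle$ whenever $v$ can be reached from $u$ in at most $p$ steps. For a $p$-approximation algorithm, it suffices either to certify that $G$ is not Hamiltonian or to find a Hamiltonian cycle in $G^p$. An, Kleinberg, and Shmoys~\cite{AKS} showed that a spanning circuit with at most $k$ visits to each vertex can be shortcut into a Hamiltonian cycle of $G^{2k-1}$. They obtained such a circuit, with $k=\lceil4\beta\rceil$, from a $\beta$-thin tree, that is, a spanning tree with at most $\beta$ times as many edges in each cut as the symmetrized Held-Karp solution has weight. The trees of Asadpour, Goemans, M\k{a}dry, Oveis Gharan, and Saberi~\cite{AGMOS} then gave an $O(\log n/\log\log n)$-approximation algorithm.

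Later progress has come from thinner trees. Anari and Oveis Gharan~\cite{AO} proved that $\mathrm{poly}(\log\log n)$-thin trees exist. Two recent manuscripts of OpenAI~\cite{O1,O2} prove the strong thin tree conjecture and make it algorithmic: for an absolute constant $\gamma$, one can find in any $k$-edge-connected multigraph a spanning tree that contains at most a $\gamma/k$ fraction of every cut. This gives $\beta=\gamma/2$, and so the reduction of~\cite{AKS} yields the constant ratio $2\lceil2\gamma\rceil-1$. To our knowledge, this is the best previous guarantee. The thin tree theorem is stated without a numerical value of $\gamma$. Its proof combines the geometric machinery of~\cite{AO} with the solution of the Kadison-Singer problem, in a sparsification step that applies once the connectivity exceeds a very large absolute threshold. Matching our ratio through this reduction would require $\gamma\leq7.5$.

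We construct the degree-bounded circuit directly. We remove a circuit of small degree from $G$, and recurse on the strongly connected components of the remainder. This produces a laminar family of strongly connected sets, which we call blocks. To connect all of the removed circuits, it is enough to reach the circuit of each block by one path that starts outside the block. We show that a Held-Karp solution supplies such paths fractionally, with constant total flow through each vertex. If every block is given a private copy of the part of the network that it uses, then the paths of all blocks can be rounded by a single flow computation.

The difficulty is that a vertex now has a copy for every block containing it, and each copy contributes its own rounding error. Two ideas overcome this. First, we choose the removed circuits so that the flow of a block decays geometrically as it spreads into the descendants of that block. Second, we round in phases of increasing coarseness, and in each phase a block gives up those few of its paths that run alongside the path of a distant ancestor for many levels. The flow on these paths moves to the shared part of the network, where it causes no further error of its own. In the end, at most four private copies of any vertex are in use.

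Several ingredients have precedents. Svensson~\cite{S15} forces an integral circulation to enter a set by sending flow through an auxiliary vertex, and restores the balance with a path inside the set; our private copies extend this device from a partition to a laminar family. The relation between depth-first search and cycle separators of digraphs is due to Kao~\cite{K88}. Repeated coarsening with summable losses is also used in thin tree constructions~\cite{HO,O1}. The threshold framework, the use of vertex capacities, and the final shortcutting step are those of~\cite{AKS}.

Section~\ref{s:pre} fixes notation and states the results that we use. Section~\ref{s:alg} presents the $29$-approximation algorithm. Section~\ref{s:cap} treats nonuniform bounds on the number of visits, and Section~\ref{s:opd} lists some remaining questions.

\section{Preliminaries}\label{s:pre}

Let $G=(V,A)$ be a loopless digraph on $n\geq2$ vertices. For $S\subseteq V$, we write $G[S]$ for the induced subgraph, and $\delta^+(S)$ and $\delta^-(S)$ for the sets of arcs leaving and entering $S$. For a vector $x$ and a set $B$ of its coordinates, $x(B):=\sum_{b\in B}x_b$. A \emph{circuit} is a closed directed walk, possibly consisting of one vertex and no arcs. Its number of \emph{visits} to $v$ is the number of times that it leaves $v$. A circuit may be represented by the multiplicities of its arcs.

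We will round rational solutions of the linear system
\begin{equation}\label{e:lp}
\begin{cases}
x(\delta^+(v))=x(\delta^-(v)), &\forall v\in V;\\
x(\delta^-(S))\geq 1, &\forall S\subsetneq V,\ S\neq\emptyset;\\
x\geq 0.&
\end{cases}
\end{equation}
We abbreviate $x(\delta^+(v))$ as $x(v)$. If \eqref{e:lp} is feasible, then $G$ is strongly connected. Adding the constraints $x(v)=1$ for all $v$ gives the \emph{Held-Karp relaxation}~\cite{HK}, which is feasible whenever $G$ is Hamiltonian. With any rational bounds on the values $x(v)$, the system can be solved in polynomial time~\cite{GLS}.

The following shortcutting result is due to An, Kleinberg, and Shmoys~\cite[Lemma~3]{AKS}.
\begin{lemma}\label{l:aks}
If a spanning circuit of $G$ with at most $k$ visits to each vertex is given, then a Hamiltonian cycle of $G^{2k-1}$ can be computed in polynomial time.
\end{lemma}

For $\eta>0$, let $\lfloor\alpha\rfloor_\eta$ and $\lceil\alpha\rceil_\eta$ denote $\alpha$ rounded down and up to a multiple of $\eta$. The next statement is the integrality theorem for circulations~\cite{S03}, scaled by $\eta$.
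\begin{lemma}\label{l:flow}
Given a nonnegative rational circulation $f$ in a digraph and a rational $\eta>0$, one can find in polynomial time a circulation $f'$ with $f'_a\in\{\lfloor f_a\rfloor_\eta,\lceil f_a\rceil_\eta\}$ for every arc $a$.
\end{lemma}

An \emph{in-tree} is a rooted tree whose arcs point toward the root, and an \emph{out-tree} is one whose arcs point away from it. In an in-tree, the \emph{subtree} of $v$ consists of the vertices whose path to the root contains $v$.
\begin{definition}\label{d:search}
Let $G[S]$ be strongly connected. A spanning in-tree of $G[S]$ is a \emph{search tree} if every nonempty $C\subseteq S$ with $G[C]$ strongly connected has a vertex whose subtree contains all of $C$.
\end{definition}
\noindent A search tree with any prescribed root is obtained by depth-first search on the reverse of $G[S]$. Indeed, by the white-path theorem~\cite{CLRS}, the first vertex of $C$ to be discovered has the required property.

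\section{Algorithm}\label{s:alg}

In this section we round a solution $x$ of \eqref{e:lp} to a degree-bounded spanning circuit, and then derive the approximation algorithm. We first describe a structure whose integral solutions yield spanning circuits. We then construct a fractional solution, and finally round it.

The algorithm has an integer parameter $t\geq2$, which determines the numbers
\[
\lambda:=\frac{3\cdot4^{t-1}}{3\cdot4^{t-1}-t-1}
\qquad\text{and}\qquad
\eta_i:=\frac{\lambda}{3\cdot4^{i-1}}\quad(i\geq1).
\]
Note that $1/\eta_t$ is an integer and that $\lambda=1+(t+1)\eta_t$. For the bottleneck problem we only need $t=2$, in which case $\lambda=4/3$ and $\eta_2=1/9$. Running times in this section are polynomial in $t$ and the size of the input.

\begin{definition}\label{d:dec}
A \emph{decomposition} of $G$ consists of a rooted tree of vertex sets, called \emph{blocks}, whose root is $V$, together with a spanning in-tree $T$ of $G$. Each block $S$ has a \emph{hub} $z_S\in S$ and a circuit $W_S$ in $G[S]$ that contains $z_S$. The vertex set $Z_S$ of $W_S$ is the \emph{core} of $S$. We require that
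\begin{enumerate}[(a)]
\item the children of $S$ are the strongly connected components of $G[S\setminus Z_S]$;
\item $T[S]$ is an in-tree rooted at $z_S$.
\end{enumerate}
\end{definition}

The cores are nonempty and partition $V$, so there are at most $n$ blocks. We write $C^{(i)}$ for the ancestor $i$ levels above a block $C$, with $C^{(0)}=C$. If $v\in Z_C$, then the blocks containing $v$ are exactly the blocks $C^{(i)}$. By (b), a directed path of $T$ can leave a block only from its hub, and it never returns to that block.

A \emph{link} of a block $S\neq V$ is a pair $\ell=(S,a)$ with $a=\langle u,v\rangle\in\delta^-(S)$. Its \emph{tail} is $u$, and its \emph{path} $P_\ell$ is the path of $T$ from $v$ to $z_S$, which lies inside $S$. The link stands for the walk from $u$ to $z_S$ formed by $a$ and $P_\ell$. It \emph{passes} a block $C$ if $P_\ell$ meets $C$. Thus a link of $C^{(i)}$ passes $C$ if and only if its path contains $z_C$. The root $V$ has no links.

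Given nonnegative values $y_\ell$ on the links, let $y(S)$ be the total value of the links of $S$, and let
\[
y_i(C):=\text{the total value of the links of $C^{(i)}$ that pass $C$}.
\]
In particular, $y_0(C)=y(C)$. We set $y_i(C)=0$ if $C^{(i)}$ does not exist.

\begin{definition}\label{d:lc}
Let $g$ and $y$ be nonnegative vectors on the arcs and on the links, respectively. Let $\load(v)$ be $g(\delta^+(v))$ plus the total value of the links with tail $v$. The pair $(g,y)$ is a \emph{linked circulation} if, for every block $S$ and every $v\in Z_S$,
\begin{equation}\label{e:cons}
\load(v)=g(\delta^-(v))+[v=z_S]\,y(S),
\end{equation}
where $[v=z_S]$ is $1$ if $v=z_S$ and $0$ otherwise.
\end{definition}
\noindent In other words, $(g,y)$ is a circulation when each link is viewed as a single arc from its tail to the hub of its block.

\begin{lemma}\label{l:expand}
Let $(g,y)$ be an integral linked circulation with $y(S)=1$ for every block $S\neq V$, and suppose that each circuit $W_S$ visits each vertex at most $7$ times. Then one can find in polynomial time a spanning circuit of $G$ that, for every block $C$, visits each $v\in Z_C$ at most $\load(v)+\sum_{i\geq0}y_i(C)+7$ times.
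\end{lemma}
\begin{proof}
Form a multigraph $H$ on $V$ from $g_a$ copies of each arc $a$, the walks of the links of value $1$, and all circuits $W_S$. By \eqref{e:cons}, indegree equals outdegree at every vertex of $H$. A vertex $v\in Z_C$ lies on only one of the circuits $W_S$, and a link whose path contains $v$ belongs to some $C^{(i)}$ and passes $C$. Hence the outdegree of $v$ obeys the stated bound.

It remains to show that $H$ is connected. Let $K$ be the vertex set of a connected component of $H$. Since $H$ is balanced, $G[K]$ is strongly connected. Let $S$ be the smallest block containing $K$. Then $K$ meets $Z_S$, because otherwise it would lie in a child of $S$. As $H$ contains $W_S$, we have $z_S\in K$. If $S\neq V$, the walk of a link of $S$ joins $z_S$ to a vertex outside $S$, contradicting $K\subseteq S$. Thus every component contains $z_V$.
\end{proof}

We next construct a decomposition and a fractional linked circulation in which the flow of each block is spread thinly over its distant descendants. The cores will come from the following observation.

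\begin{lemma}\label{l:core}
Let $G[S]$ be strongly connected, and let $Y$ be an in-tree in $G[S]$ with at most $p$ leaves. One can find in polynomial time a circuit in $G[S]$ that contains every vertex of $Y$ and visits each vertex at most $p+1$ times.
\end{lemma}
\begin{proof}
This is trivial if $Y$ has one vertex. Otherwise, partition the arcs of $Y$ into at most $p$ directed paths, one starting at each leaf. Order these paths cyclically, and join the end of each to the start of the next by a simple path in $G[S]$. A vertex is left at most once along $Y$, and at most once along each joining path.
\end{proof}

\begin{lemma}\label{l:build}
Given a solution $x$ of \eqref{e:lp}, one can find in polynomial time a decomposition and a linked circulation such that
\begin{enumerate}[(i)]
\item $y(S)=\lambda$ for every block $S\neq V$;
\item each circuit $W_S$ visits each vertex at most $7$ times;
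\item $y_i(C)\leq\eta_i$ for every block $C$ and every $i\geq1$;
\item $\load(v)\leq\lambda(x(v)+1)$ for every vertex $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
We create the blocks from the top down, and modify $T$ along the way. While a block $S$ waits to be processed, $T[S]$ is a search tree rooted at $z_S$. The block also carries a demand vector $d_S\in\mathbb{R}_+^S$ and, if $S\neq V$, an \emph{entry arc} $e_S\in\delta^-(S)$. Informally, $d_S(S)$ units of flow arrive on $e_S$, and $S$ is responsible for delivering $d_S(v)$ units to each $v\in S$.

Initially $V$ is the only block, $z_V$ is arbitrary, $T$ is a search tree rooted at $z_V$, and $d_V=0$. A block $S$ is processed in four steps.

\begin{enumerate}[1.]
\item \emph{Links.} If $S=V$, set $r^S:=0$. Otherwise, greedily choose $r^S\in\mathbb{R}_+^A$, supported on $\delta^-(S)$ and of total value $\lambda-d_S(S)$, such that the sum of all vectors $r^{S'}$ chosen so far is at most $\lambda x$. Give each link $(S,a)$ the value $r^S_a$, and add $d_S(S)$ to the value of $(S,e_S)$.

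\item \emph{Core.} For every $i\geq0$ and every link $\ell$ of $S^{(i)}$ that passes $S$, place weight $y_\ell/\eta_{i+1}$ on the first vertex of $P_\ell$ that lies in $S$. Let $Y$ consist of $z_S$ and all vertices whose subtree in $T[S]$ has weight greater than $1$. Then $T[Y]$ is an in-tree rooted at $z_S$. Obtain $W_S$ by applying Lemma~\ref{l:core} to it.

\item \emph{Children.} Create a child for each strongly connected component $C$ of $G[S\setminus Z_S]$. Let $z_C$ be the vertex of $C$ whose subtree in $T[S]$ contains $C$. Then, for each child $C$, replace the arcs of $T$ that leave the vertices of $C\setminus\{z_C\}$ by a search tree of $G[C]$ rooted at $z_C$.

\item \emph{Demands.} Let $d'(v):=d_S(v)+r^S(\delta^-(v))$ for $v\in S$, so that $d'(S)=y(S)$. Contract each child to a single node in $G[S]$, and take a spanning out-tree of the result rooted at $z_S$. Let $h^S\in\mathbb{R}_+^A$ be the flow on the arcs of this out-tree that starts at $z_S$ and delivers $d'(v)$ to each $v\in Z_S$ and $d'(C)$ to each child $C$. For each child $C$, let $e_C$ be the arc of the out-tree entering $C$, and set $d_C(v):=d'(v)+h^S(\delta^+(v))$ for $v\in C$.
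\end{enumerate}

\begin{claim}
Step 1 can always be carried out, and (i) holds.
\end{claim}
\begin{proof}
Flow conservation in Step 4 gives $d_C(C)=h^S_{e_C}\leq y(S)\leq\lambda$, so the amount requested in Step 1 is nonnegative. By induction on the depth, for every block $S$ and $v\in S$,
\begin{equation}\label{e:dem}
d_S(v)=\sum_{S'\supsetneq S}\left(r^{S'}(\delta^-(v))+h^{S'}(\delta^+(v))\right).
\end{equation}
Among the blocks $S'$ processed before $S$, only the proper ancestors of $S$ can have $r^{S'}(\delta^-(S))>0$. By \eqref{e:dem}, they use at most $d_S(S)$ on this cut in total. Since $\lambda x(\delta^-(S))\geq\lambda$, at least $\lambda-d_S(S)$ remains available. Step 1 then makes $y(S)=\lambda$.
\end{proof}

\begin{claim}\label{c:tree}
After Step 3, $T$ is a spanning in-tree that satisfies Definition~\ref{d:dec}(b) for all blocks created so far. The step does not change which links pass a previously created block.
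\end{claim}
\begin{proof}
Let $D(v)$ be the distance from $v\in S$ to $z_S$ in the old tree. From a vertex $v$ of a child $C$, the new arcs lead within $C$ to $z_C$, and $D(z_C)\leq D(v)$. From the hub of a child, or from a vertex of $Z_S\setminus\{z_S\}$, we follow an old arc, and $D$ decreases. Hence every vertex of $S$ still reaches $z_S$ within $S$. The arcs leaving $z_S$ and the vertices outside $S$ are unchanged. Therefore a path to the root can change only between its first vertex in $S$ and $z_S$. Every previously created block either contains $S$ or is disjoint from it, and both assertions follow.
\end{proof}

\begin{claim}
Properties (ii) and (iii) hold.
\end{claim}
\begin{proof}
We prove by induction on the depth that every block $C$ satisfies
\[
\Phi(C):=\sum_{i\geq1}\frac{y_i(C)}{\eta_i}\leq1,
\]
which implies (iii). By Claim~\ref{c:tree}, $\Phi(C)$ does not change after the step that creates $C$. We have $\Phi(V)=0$. If $\Phi(S)\leq1$, then the total weight placed in Step 2 is
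\[
\frac{y(S)}{\eta_1}+4\Phi(S)\leq3+4=7.
\]
If $Y\neq\{z_S\}$, the leaves of $T[Y]$ have disjoint subtrees, each of weight greater than $1$. There are thus at most $6$ leaves, and Lemma~\ref{l:core} gives (ii).

Deleting $Y$ from the old tree $T[S]$ leaves a collection of subtrees, which we call \emph{branches}. Each has weight at most $1$. For a child $C$, we have $z_C\notin Y$ because $Y\subseteq Z_S$, and so $C$ lies in a single branch. Consequently, in the new tree a path that starts in a branch still stays in that branch until it reaches $Y$, and then stays in $Y$ until it reaches $z_S$. Every link $\ell$ of $C^{(i+1)}=S^{(i)}$ that passes $C$ has therefore placed its weight $y_\ell/\eta_{i+1}$ in the branch containing $C$. This shows $\Phi(C)\leq1$.
\end{proof}

Finally, we define $g$. Let $r:=\sum_Sr^S$ and $h:=\sum_Sh^S$. Let $\bar h^S$ be obtained from $h^S$ by setting the entry arcs of the children of $S$ to zero, and put
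\[
g:=(\lambda x-r)+\sum_S\bar h^S\geq0.
\]
The flow $h^S_{e_C}=d_C(C)$ removed from an entry arc is exactly what Step 1 added to the link $(C,e_C)$. Thus $g_a+\sum_Sy_{(S,a)}=\lambda x_a+h_a$ for each arc $a$, and
\begin{equation}\label{e:load}
\load(v)=\lambda x(v)+h(\delta^+(v)).
\end{equation}
Let $v\in Z_S$. Conservation of $h^S$ at $v$, together with \eqref{e:dem}, gives
\begin{equation}\label{e:hcons}
h^S(\delta^-(v))+[v=z_S]\,y(S)=r(\delta^-(v))+h(\delta^+(v)).
\end{equation}
The left side is the amount of $h^S$ that reaches $v$, which is at most $\lambda$. Hence $h(\delta^+(v))\leq\lambda$, and (iv) follows from \eqref{e:load}. In the out-tree of a proper ancestor of $S$, an arc with head $v$ is the entry arc of a child of that ancestor. Therefore
\[
g(\delta^-(v))=\lambda x(v)-r(\delta^-(v))+h^S(\delta^-(v)).
\]
Combining this with \eqref{e:load} and \eqref{e:hcons} gives \eqref{e:cons}, so $(g,y)$ is a linked circulation.

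At most $n$ blocks are processed. If $Q$ is a common denominator of $\lambda$ and the entries of $\lambda x$, then all flow values and demands are multiples of $1/Q$. The construction thus takes polynomial time.
\end{proof}

From now on the decomposition is fixed. We change the linked circulation by two operations, of which the first is \emph{$\eta$-rounding}.

\begin{lemma}\label{l:round}
Given a rational linked circulation and a rational $\eta>0$, one can find in polynomial time a linked circulation whose entries are multiples of $\eta$, and in which every $\load(v)$ and every $y_i(C)$, $i\geq0$, equals its old value rounded down or up to a multiple of $\eta$.
\end{lemma}
\begin{proof}
Build a network with two nodes $v^-,v^+$ and an arc $\langle v^-,v^+\rangle$ for each $v\in V$, and an arc $\langle u^+,v^-\rangle$ for each $\langle u,v\rangle\in A$. For each block $S\neq V$, add a private copy of $T[S]$ on new nodes $v^S$, $v\in S$, and an arc from the root of this copy to $z_S^-$. For each link $(S,\langle u,v\rangle)$, add the arc $\langle u^+,v^S\rangle$.

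Linked circulations correspond exactly to nonnegative circulations in this network, with $g$ on the arcs $\langle u^+,v^-\rangle$ and $y$ on the arcs $\langle u^+,v^S\rangle$. The flow on $\langle v^-,v^+\rangle$ is $\load(v)$. If $C^{(i)}=S\neq V$, the flow on the unique arc leaving the copy of $z_C$ in the private tree of $S$ is $y_i(C)$. Now apply Lemma~\ref{l:flow}.
\end{proof}

The second operation \emph{releases} an amount $\alpha\leq y_\ell$ from a link $\ell=(S,a)$. It subtracts $\alpha$ from $y_\ell$, and adds $\alpha$ to $g$ on $a$ and on every arc of $P_\ell$. The result is again a linked circulation. The load grows by at most $\alpha$ at the vertices of $P_\ell$, and is unchanged elsewhere. Neither operation can make a zero value $y_i(C)$ positive.

We cannot simply apply $1$-rounding, since many small values $y_i(C)$ with the same $C$ might all be rounded up. We use releases to reduce the number of positive values first.

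\begin{definition}
A linked circulation is \emph{$s$-sparse} if, for every block $C$, there are at most $s$ indices $i\geq s$ with $y_i(C)>0$.
\end{definition}

\begin{lemma}\label{l:prune}
Let $s\geq1$. Suppose that the entries of a linked circulation are multiples of $\eta_s$, and that $y_i(C)\leq\eta_s$ for all blocks $C$ and all $i\geq s$. Then it can be made $s$-sparse in polynomial time by releasing multiples of $\eta_s$, with at most $s\eta_s$ released in total from the links of any one block.
\end{lemma}
\begin{proof}
Call a link \emph{remote} for $C$ if it currently has positive value, passes $C$, and belongs to $C^{(i)}$ for some $i\geq s$. By hypothesis, each ancestor of $C$ has at most one link that is remote for $C$.

We treat the blocks in order of nondecreasing depth. When it is the turn of $S$, we do the following for every link $\ell$ that is remote for $S$, and every block $C'$ that lies exactly $s$ levels below $S$ and is passed by $\ell$: we release in full all links of $S$ that pass $C'$.

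We claim that, once all proper ancestors of a block $C$ have had their turn, at most $s$ links are remote for $C$. Otherwise, there are two remote links, $\ell$ of $C^{(j)}$ and $\ell'$ of $S:=C^{(i)}$, with $i\geq s$ and $j\geq i+s$. Since $\ell$ passes $C\subseteq S$ and values never increase, $\ell$ was remote for $S$ at the turn of $S$. Both links pass $C^{(i-s)}$, which lies exactly $s$ levels below $S$. Hence $\ell'$ was released, a contradiction. The claim shows that the final linked circulation is $s$-sparse.

The claim also shows that at most $s$ links are remote for a block $S$ at its turn. It remains to see that each such link $\ell$ causes a release of at most $\eta_s$. If $\ell$ passes no block that is $s$ levels below $S$, it causes no release. Otherwise, let $C^*$ be the last such block along $P_\ell$. Suppose that a link $\ell'$ of $S$ is released because both $\ell$ and $\ell'$ pass $C'$. The two paths contain $z_{C'}$, and they coincide from there to $z_S$, as both follow $T$. Thus $\ell'$ passes $C^*$ as well. The total value of all such links $\ell'$ is at most $y_s(C^*)\leq\eta_s$.
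\end{proof}

Alternating the two operations gives the degree-bounded spanning circuit.

\begin{lemma}\label{l:main}
Given a solution $x$ of \eqref{e:lp}, one can find in polynomial time a spanning circuit of $G$ whose number of visits to each vertex $v$ is at most
\[
\big\lceil\lambda(x(v)+1)+(t+1)(t+2)\eta_t\big\rceil+2t+7.
\]
\end{lemma}
\begin{proof}
Let $s_0$ be the smallest of the numbers $t,2t,4t,\ldots$ that is at least $n$. Starting from the output of Lemma~\ref{l:build}, we run one \emph{phase} for each $s=s_0,s_0/2,\ldots,t$. Phase $s$ applies $\eta_s$-rounding and then Lemma~\ref{l:prune}. After the last phase, we \emph{trim} each block $S\neq V$ by releasing multiples of $\eta_t$ from its links until $y(S)=1$. Finally, we apply $1$-rounding and Lemma~\ref{l:expand}. There are $O(\log n)$ phases, and each $\eta_s$ has $O(n+t)$ bits, so the running time is polynomial.

We first check that these steps are valid. For $i\geq s$, we initially have $y_i(C)\leq\eta_i\leq\eta_s$. Releases do not increase $y_i(C)$, and $\eta_s$ is a multiple of every rounding unit used up to and including phase $s$. Hence this bound still holds after the rounding of phase $s$, and Lemma~\ref{l:prune} applies. For the same reason, $y(S)\leq\lambda$ throughout the phases.

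Next we show that, for $S\neq V$,
\begin{equation}\label{e:mass}
y(S)\geq\lambda-(s+1)\eta_s\qquad\text{at the end of phase $s$.}
\end{equation}
At the start of phase $s$, we have $y(S)\geq\lambda-(2s+1)\eta_{2s}$, by induction or, in the first phase, by Lemma~\ref{l:build}(i). Since $\eta_s=4^s\eta_{2s}$, this is at least $\lambda-\eta_s$, which is a multiple of $\eta_s$. Rounding preserves this lower bound, and Lemma~\ref{l:prune} releases at most $s\eta_s$. This proves \eqref{e:mass}. For $s=t$ it reads $y(S)\geq1$. As $1$ is a multiple of $\eta_t$, trimming is possible, and the final rounding preserves $y(S)=1$.

Now fix a block $C$ and a vertex $v\in Z_C$, and let $L:=\lambda(x(v)+1)$. Just after the rounding of phase $s$, the linked circulation is $2s$-sparse. This follows from the preceding phase or, in the first phase, from the fact that all depths are less than $n$. At that moment, therefore,
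\begin{equation}\label{e:far}
\text{at most $3s$ indices $i\geq s$ have $y_i(C)>0$, and each has $y_i(C)=\eta_s$.}
\end{equation}
Only releases from links of the blocks $C^{(i)}$ that pass $C$ can increase $\load(v)$. In phase $s$, each of the $s$ indices $i<s$ contributes at most $s\eta_s$, and by \eqref{e:far} the other indices contribute at most $3s\eta_s$ together. The releases of phase $s$ thus increase $\load(v)$ by at most $(s^2+3s)\eta_s$.

We deduce that
\begin{equation}\label{e:phase}
\load(v)\leq\lceil L\rceil_{\eta_s}+2\eta_s\qquad\text{just after the rounding of phase $s$.}
\end{equation}
In the first phase, this follows from Lemma~\ref{l:build}(iv). If it holds in phase $2s$, then at the end of that phase
\[
\load(v)\leq\lceil L\rceil_{\eta_{2s}}+(4s^2+6s+2)\eta_{2s}\leq\lceil L\rceil_{\eta_s}+2\eta_s,
\]
because $4s^2+6s+2\leq2\cdot4^s$ for $s\geq2$. The right side is a multiple of $\eta_s$, so the bound survives the next rounding.

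We account for the releases of the last phase and of the trimming together. In them, each block releases at most $\lambda-1=(t+1)\eta_t$. Let $m$ be the number of indices $i\geq t$ with $y_i(C)>0$ after trimming; by $t$-sparsity, $m\leq t$. These $m$ indices have released nothing through $C$, since releases are multiples of $\eta_t$ and their values $y_i(C)$ were only $\eta_t$. By \eqref{e:far} and \eqref{e:phase}, after trimming we have
\begin{align*}
\load(v)&\leq\lceil L\rceil_{\eta_t}+\big(2+t(t+1)+(3t-m)\big)\eta_t\\
&=\big\lceil L+(t+1)(t+2)\eta_t\big\rceil_{\eta_t}+(t-m)\eta_t\\
&\leq\big\lceil L+(t+1)(t+2)\eta_t\big\rceil+(t-m),
\end{align*}
where the last step uses that $1/\eta_t$ is a positive integer. The last expression is an integer, so it also bounds $\load(v)$ after the final rounding. At that point each $y_i(C)$ is at most $y(C^{(i)})\leq1$, and at most $t+m$ of these values are positive. Hence $\sum_iy_i(C)\leq t+m$, and Lemma~\ref{l:expand} gives the stated bound.
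\end{proof}

For a Held-Karp solution and $t=2$, the bound of Lemma~\ref{l:main} is $\lceil\frac83+\frac{12}9\rceil+4+7=15$. Together with Lemma~\ref{l:aks}, this proves the following.

\begin{theorem}\label{t:power}
If the Held-Karp relaxation of a digraph $G$ is feasible, then a spanning circuit of $G$ with at most $15$ visits to each vertex, and a Hamiltonian cycle of $G^{29}$, can be found in deterministic polynomial time.
\end{theorem}

The approximation algorithm now follows by the threshold argument of~\cite{AKS}.

\begin{theorem}\label{t:main}
The bottleneck asymmetric traveling salesman problem with metric costs has a deterministic polynomial-time $29$-approximation algorithm.
\end{theorem}
\begin{proof}
For each of the at most $n(n-1)$ distinct arc costs $\tau$, let $G_\tau$ be the digraph of arcs with cost at most $\tau$. Find the smallest such value $\tau^*$ for which the Held-Karp relaxation of $G_{\tau^*}$ is feasible. An optimal tour is a feasible solution when $\tau$ is its own bottleneck cost, so $\tau^*$ is at most the optimum. Theorem~\ref{t:power} gives a Hamiltonian cycle of $G_{\tau^*}^{29}$. By the triangle inequality, each of its arcs costs at most $29\tau^*$.
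\end{proof}

\section{Improved Bound for Large Vertex Capacities}\label{s:cap}

Suppose now that each vertex $v$ has its own bound $b_v$ on the number of visits. Augmenting a thin tree as in~\cite{AKS} guarantees these bounds only up to a factor proportional to the thinness. In Lemma~\ref{l:main}, by contrast, the only multiplicative loss is $\lambda$, which tends to $1$ exponentially fast in $t$.

\begin{theorem}\label{t:cap}
There is a deterministic polynomial-time algorithm that, given a digraph $G$, positive integers $b_v$ for $v\in V$, and a rational $\epsilon\in(0,\frac12]$, does one of the following:
\begin{enumerate}[(i)]
\item it correctly reports that no spanning circuit visits each $v$ at most $b_v$ times;
\item it finds a spanning circuit with at most $(1+\epsilon)b_v+O(\log(1/\epsilon))$ visits to each $v$.
\end{enumerate}
\end{theorem}
\begin{proof}
The arc multiplicities of a spanning circuit that respects the bounds satisfy \eqref{e:lp} and $x(v)\leq b_v$ for all $v$. If this system is infeasible, we report (i). Otherwise, we apply Lemma~\ref{l:main} to a solution, using the smallest $t\geq2$ for which $\lambda\leq1+\epsilon$. Then $t=O(\log(1/\epsilon))$.

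For every $t\geq2$ we have $(t+1)(3t+10)\leq3\cdot4^t$, which is equivalent to $(t+1)(t+2)\eta_t\leq\frac43$ and implies $\lambda\leq\frac43$. The number of visits to $v$ is therefore at most $\lceil(1+\epsilon)b_v+\frac83\rceil+2t+7\leq(1+\epsilon)b_v+2t+11$.
\end{proof}

Taking $\epsilon=1/B$ makes the error purely additive.

\begin{corollary}\label{c:add}
Let $B\geq2$ and $b_v\leq B$ for all $v$. If $G$ has a spanning circuit with at most $b_v$ visits to each $v$, then one with at most $b_v+O(\log B)$ visits to each $v$ can be found in polynomial time.
\end{corollary}

\section{Open Problems and Discussion}\label{s:opd}

Unless P=NP, the best achievable ratio for the bottleneck asymmetric TSP lies between $2$ and $29$. An, Kleinberg, and Shmoys~\cite[Question~1]{AKS} asked whether feasibility of the Held-Karp relaxation makes some fixed power of a digraph Hamiltonian. That such a power exists already follows from~\cite{O1}. Theorem~\ref{t:power} gives an independent proof with an explicit exponent, which we have no reason to believe is tight.

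\begin{question}
What is the least $p$ such that $G^p$ is Hamiltonian whenever the Held-Karp relaxation of $G$ is feasible?
\end{question}

Of our $15$ visits, seven come from the circuit through the core, four from the paths of links, and four from the remaining flow. Shortcutting then loses a further factor of almost two. Lemma~\ref{l:aks} works with an arbitrary traversal of the multigraph that we construct, and a carefully chosen traversal might reduce this last loss.

For undirected spanning trees, degree bounds can be met up to an additive error of one~\cite{FR,SL}. Corollary~\ref{c:add} suggests asking for a similar statement about directed spanning circuits.

\begin{question}
Does every solution $x$ of \eqref{e:lp} admit a spanning circuit of $G$ with at most $x(v)+O(1)$ visits to each vertex $v$?
\end{question}

Finally, our algorithm routes flow inside a block along arbitrary arcs, however small their values in $x$. This is harmless when only vertex degrees matter, and it is the reason that we can do without thin trees. It also means that we obtain no bound on general cuts, or on the total cost relative to that of $x$. It would be interesting to achieve small constant guarantees for the bottleneck and min-sum objectives with a single tour.

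\begin{thebibliography}{99}

\bibitem{AKS} H.-C. An, R. Kleinberg, and D. B. Shmoys. Approximation algorithms for the bottleneck asymmetric traveling salesman problem. arXiv:2012.14233, 2020. Preliminary version in \emph{APPROX}, 2010.

\bibitem{AO} N. Anari and S. Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. In \emph{FOCS}, pages 20--39, 2015.

\bibitem{AGMOS} A. Asadpour, M. X. Goemans, A. M\k{a}dry, S. Oveis Gharan, and A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. \emph{Operations Research}, 65(4):1043--1061, 2017.

\bibitem{C76} N. Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Report 388, GSIA, Carnegie Mellon University, 1976.

\bibitem{CLRS} T. H. Cormen, C. E. Leiserson, R. L. Rivest, and C. Stein. \emph{Introduction to Algorithms}. MIT Press, third edition, 2009.

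\bibitem{FR} M. F\"urer and B. Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. \emph{Journal of Algorithms}, 17(3):409--423, 1994.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. \emph{Combinatorica}, 1(2):169--197, 1981.

\bibitem{HO} N. J. A. Harvey and N. Olver. Pipage rounding, pessimistic estimators and matrix concentration. In \emph{SODA}, 2014.

\bibitem{HK} M. Held and R. M. Karp. The traveling-salesman problem and minimum spanning trees. \emph{Operations Research}, 18(6):1138--1162, 1970.

\bibitem{K88} M.-Y. Kao. All graphs have cycle separators and planar directed depth-first search is in DNC. In \emph{Aegean Workshop on Computing}, 1988.

\bibitem{KKO} A. R. Karlin, N. Klein, and S. Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. In \emph{STOC}, 2021.

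\bibitem{L81} H. T. Lau. Finding EPS-graphs. \emph{Monatshefte f\"ur Mathematik}, 92:37--40, 1981.

\bibitem{O1} OpenAI. The strong thin tree conjecture. Preprint, \url{github.com/openai/math}, September 2026.

\bibitem{O2} OpenAI. A polynomial-time construction of strong thin trees. Preprint, \url{github.com/openai/math}, September 2026.

\bibitem{PR} R. G. Parker and R. L. Rardin. Guaranteed performance heuristics for the bottleneck traveling salesman problem. \emph{Operations Research Letters}, 2(6):269--272, 1984.

\bibitem{S03} A. Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem{S78} A. I. Serdyukov. On some extremal walks in graphs (in Russian). \emph{Upravlyaemye Sistemy}, 17:76--79, 1978.

\bibitem{SL} M. Singh and L. C. Lau. Approximating minimum bounded degree spanning trees to within one of optimal. In \emph{STOC}, 2007.

\bibitem{S15} O. Svensson. Approximating ATSP by relaxing connectivity. In \emph{FOCS}, 2015. arXiv:1502.02051.

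\bibitem{STV} O. Svensson, J. Tarnawski, and L. A. V\'egh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. \emph{Journal of the ACM}, 67(6), 2020.

\bibitem{TV} V. Traub and J. Vygen. An improved approximation algorithm for the asymmetric traveling salesman problem. \emph{SIAM Journal on Computing}, 51(1):139--173, 2022.

\bibitem{V26} J. Vygen. Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334, 2026.

\end{thebibliography}

\end{document}
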